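\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\grad}{\operatorname{grad}}
\def\<{\langle}
\def\>{\rangle}
\def\a{\alpha}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\proof{\noindent\emph{Proof: }}
\def\qed{\hfill$\square$\medskip}
\begin{document}

\title{Rigidity of $C^{1,\alpha}$ isometric immersions in low codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $p$ there is an exponent $\a_p<1$ such that any $C^{1,\a}$ isometric
immersion, $\a>\a_p$, between space forms of equal curvature and dimensions
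$n>p$ and $n+p$ has rulings of dimension $n-p$. Hence the theorems of Cartan,
Tompkins, Hartman and Ferus hold below the class $C^2$ in their full range of
codimensions, and the Nash--Kuiper theorem cannot hold for all H\"older
exponents unless the codimension is at least the dimension. We also extend
the rigidity theorems of Beez--Killing and Allendoerfer to H\"older classes.
\end{abstract}

A smooth Euclidean submanifold of low codimension has little freedom to bend.
By the Beez--Killing theorem, a hypersurface with three nonzero principal
curvatures is rigid, and Allendoerfer \cite{al} extended this fact to any
codimension. The nonflat hypersurfaces that do deform were described by Sbrana
and Cartan, and those that bend infinitesimally by Sbrana and by Dajczer and
Vlachos \cite{dv}. All these descriptions start from the affine leaves of
relative nullity that the Gauss equation provides. The same holds for flat
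submanifolds $M^n\subset\R^{n+p}$, whose relative nullity is at least $n-p$;
see Chern and Kuiper \cite{ck}. This inequality lies behind the classical
theorems of Cartan \cite{ca}, Tompkins \cite{to}, Hartman \cite{ha} and
Ferus \cite{fe}.

None of this survives in the class $C^1$. Nash \cite{na} and Kuiper \cite{ku}
showed that any strictly short immersion of positive codimension is a uniform
limit of $C^1$ isometric immersions. A basic problem is to decide for which
exponents their theorem holds in $C^{1,\a}$. For surfaces in $\R^3$ it fails
if $\a>2/3$, by the work of Borisov \cite{bo}; see Conti, De Lellis and
Sz\'ekelyhidi \cite{cds}. In the same range, De Lellis and Pakzad \cite{dp}
proved that flat surfaces in $\R^3$ are ruled. For hypersurfaces of dimension
$n$ the theorem holds if $\a<1/(2n-1)$; see \cite{chi} and \cite{in}.

In higher codimension there may be no threshold below one. One speaks of
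\emph{full flexibility} when the Nash--Kuiper theorem holds for all smooth
metrics on a ball and all $\a<1$. K\"all\'en \cite{ka} obtained this in large
codimension, and Lewicka \cite{le} for surfaces already in $\R^4$. By the
results of Cao, Hirsch, Inauen and Lewicka \cite{chil}, \cite{il} codimension
$n(n-1)/2+1$ suffices in dimension $n$. For the codimensions in between see
Lewicka and Li \cite{ll}. There, to our knowledge, no obstruction was known,
so that full flexibility could have held in codimension two for every $n$.
Borisov's theorem rests on the degree of the Gauss map of a hypersurface. The
results of \cite{ci} hold in any codimension, but concern prescribed boundary
values. The rulings found by Jerrard and Pakzad \cite{jp} require integrable
second derivatives.

Our main result gives an obstruction in every codimension $p<n$. We denote by
$\Q^n_c$ the simply connected space form of curvature $c$. H\"older conditions
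are always meant locally.

\begin{theorem}\label{main}
For each $p\geq 1$ there is $\a_p<1$ with the following property. Let
$U\subset\Q^n_c$ be open, $n>p$, and let $u\colon U\to\Q^{n+p}_c$ be an
isometric immersion of class $C^{1,\a}$ with $\a>\a_p$. Then through every point
of $U$ passes an open piece of an $(n-p)$-dimensional totally geodesic
submanifold on which $u$ is totally geodesic.
\end{theorem}

\begin{corollary}\label{cor}
The following holds for isometric immersions of class $C^{1,\a}$, where $p<n$
and $\a>\a_p$.
\begin{itemize}
\item[(i)] No strictly short map of a domain of $\R^n$ into $\R^{n+p}$ is a
uniform limit of such immersions.
\item[(ii)] Any such immersion $\R^n\to\R^{n+p}$ is a cylinder, that is, the
product of an isometric immersion $\R^p\to\R^{2p}$ with the identity of
$\R^{n-p}$. In particular, no closed flat $n$-manifold has such an immersion
into $\R^{n+p}$.
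\item[(iii)] Any such immersion $\Sf^n\to\Sf^{n+p}$ between unit spheres is
totally geodesic.
\item[(iv)] If $c<\tilde c$ and $\a>\a_{n-1}$, no open subset of $\Q^n_c$ has
such an immersion into $\Q^{2n-2}_{\tilde c}$. This applies, for instance, to
$\Hy^n$ and $\R^{2n-2}$.
\end{itemize}
\end{corollary}

The product of $n$ circles in $\R^{2n}$ contains no segment, so the range $p<n$
in Theorem \ref{main} is optimal. The dimension in $(iv)$ is also optimal,
since smooth local immersions into $\Q^{2n-1}_{\tilde c}$ exist. By $(i)$,
\emph{full flexibility requires codimension at least $n$}. Thus Lewicka's
theorem in codimension two is peculiar to surfaces, and for $n=3$ the least
codimension with full flexibility is three or four.

The proof of Theorem \ref{main} uses neither degree theory nor a weak form of
the Gauss equation of $u$. It uses that $u$ does not increase distances. If
rulings are missing, then a certain quadratic function on the graph of $u$ has
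a compact sublevel set, which we call a bump. We show that for $p<n$ every
bump contains, at a comparable height, another one that is twice as curved in
an affinely invariant sense. The curvature thus grows like a fixed negative
power of the scale, which is impossible if $\a$ is close to one.

Several ingredients are classical. The passage to sums and differences of
isometric maps, and between space forms, is due to Pogorelov \cite{po}; for
short maps it is the device of Minty \cite{mi}. The affine normalization of
sublevel sets comes from Caffarelli's work on the Monge--Amp\`ere equation
\cite{caf}. The condition $p<n$ enters through a lemma of Otsuki \cite{ot}.
The exponent $\a_p$ is obtained by compactness and is not explicit. We do not
know its best value, nor whether $(i)$ holds for every metric.

For curved submanifolds we have the following complement, with an explicit
exponent. A submanifold of codimension $p$ has \emph{type number at least
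three} at a point if there are tangent vectors $Y_1,Y_2,Y_3$ such that the
$3p$ vectors $A_aY_i$ are linearly independent, where $A_1,\ldots,A_p$ are the
shape operators of a normal basis.

\begin{theorem}\label{allen}
Let $F\colon M^n\to\R^{n+p}$ be a smooth isometric immersion of a connected
manifold with type number at least three everywhere. Then any isometric
immersion $u\colon M^n\to\R^{n+p}$ of class $C^{1,\a}$ with
$\a>(2p+1)/(2p+2)$ is congruent to $F$.
\end{theorem}

The proof of Theorem \ref{allen} is independent of the rest of the paper and is
given in the last section.

\section{Short graphs}

This section introduces a model for the graph of a short map, chosen for its
large group of symmetries, and the functions that we test it with.

\subsection{The model}

On $V=\R^n\times\R^n\times\R^p$, with points $z=(x,f,v)$, consider the
quadratic form
$$
Q(z)=\<x,f\>-|v|^2
$$
and denote also by $Q$ its polarization. A vector is \emph{vertical} if $x=0$.
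For vertical vectors we have $Q(z,z')=-\<v,v'\>$.

A \emph{short graph} over a compact convex set $\Omega\subset\R^n$ is a
continuous map $X(x)=(x,f(x),v(x))$ such that
\be\label{short}
D(x,y):=Q(X(x)-X(y))=\<x-y,f(x)-f(y)\>-|v(x)-v(y)|^2\geq 0
\ee
for all $x,y\in\Omega$. In particular, $f$ is monotone. Expanding gives
$$
D(x+h,x-h)-2D(x+h,x)-2D(x,x-h)=|v(x+h)+v(x-h)-2v(x)|^2,
$$
and hence
\be\label{second}
|v(x+h)+v(x-h)-2v(x)|^2\leq D(x+h,x-h).
\ee

Two kinds of affine maps of $V$ take short graphs to short graphs.
The \emph{vertical motions} are generated by the vertical translations and
the maps
$$
(x,f,v)\mapsto(x,f+Jx,v),\qquad (x,f,v)\mapsto(x,f+2T^tv+T^tTx,v+Tx),
$$
where $J$ is skew-symmetric and $T\colon\R^n\to\R^p$ is linear. They do not
change $D$. The \emph{dilations of factor} $\lambda>0$ are the maps
$$
(x,f,v)\mapsto(Ax+a,\lambda^2(A^t)^{-1}f,\lambda v),\qquad A\in GL(n),\;a\in\R^n.
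$$
They multiply $D$ by $\lambda^2$.

\subsection{Test functions}

A \emph{test function} is a polynomial on $V$ of the form
$$
\Phi(z)=sQ(z)+2Q(w,z)+c,\qquad s,c\in\R,\;w\in V.
$$
When a short graph is given we write $\Phi(x)$ for $\Phi(X(x))$. The affine
functions $l$ of $x$ are test functions. So are the functions
$D_y(z)=Q(z-X(y))$, for which $D_y(x)=D(x,y)$.

Set $Z_\Phi(z)=sz+w$, so that $d\Phi_z=2Q(Z_\Phi(z),\,\cdot\,)$. The
\emph{discriminant} of $\Phi$ is
\be\label{disc}
\disc\Phi=sc-Q(w)=s\Phi(z)-Q(Z_\Phi(z)),
\ee
where $z\in V$ is arbitrary. If $a$ is the $x$-component of $w$ and
$l(x)=\<b,x\>+c'$, then
\be\label{L}
L_\Phi(l):=\disc(\Phi+l)-\disc\Phi=sc'-\<a,b\>.
\ee
Thus $L_\Phi$ is a linear functional on the affine functions, and
$L_{\Phi+l}=L_\Phi$. Taking $z=X(y)$ in (\ref{disc}) we obtain
\be\label{add}
\disc(\Phi+\sigma D_y)=\disc\Phi+\sigma\Phi(y),\qquad
L_{\Phi+\sigma D_y}(l)=L_\Phi(l)+\sigma l(y).
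\ee

Let $\gamma$ be a dilation of factor $\lambda$, or a vertical motion, in which
case we set $\lambda=1$. We let it act on test functions by
$\Phi\mapsto\lambda\Phi\circ\gamma^{-1}$. By (\ref{disc}), this action
preserves the discriminant.

\section{The main result}

We now state the version of Theorem \ref{main} for short graphs and reduce it
to two opposite estimates.

A \emph{bump} of a short graph is a triple $(\Phi,S,H)$, formed by a test
function, a closed solid ellipsoid $S\subset\Omega$ with center $x_S$ and a
number $H>0$, such that:
\begin{itemize}
\item[(a)] $\Phi(x_S)=0$, $\Phi\geq 0$ on $S$, and $\Phi\geq H$ on
$S\setminus\frac12S$;
\item[(b)] $\disc\Phi\leq 1$, and $|L_\Phi(l)|\leq H^{-1}\sup_S|l|$ for every
affine function $l$.
\end{itemize}
Here $\frac12S$ is the concentric ellipsoid of half the size. We call $H$ the
\emph{height} of the bump and $H^{n/2}/|S|$ its \emph{density}, where $|S|$ is
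the volume.

Condition $(b)$ is a normalization: if $(a)$ holds, then
$(\kappa\Phi,S,\kappa H)$ is a bump for small $\kappa>0$. The simplest case is
$\Phi=2\<\nu,v\>+l$. Then $(b)$ says that $|\nu|\leq 1$, and the density plays
the role of the square root of the determinant of the shape operator in the
direction $\nu$.

Vertical motions and dilations take bumps to bumps. A dilation multiplies
heights by $\lambda$ and densities by $\lambda^{n/2}/|\det A|$. In particular,
densities are preserved by the dilation of factor $r^{-2}$ that covers
$x\mapsto(x-x_0)/r$. We call it the \emph{blow-up at $x_0$ of scale $r$}.

A short graph over a closed ball is said to be \emph{$\a$-regular} if it is of
class $C^{1,\a}$ and $D(x,y)\leq C|x-y|^{2+2\a}$ for some constant $C$. Then
$Q$ vanishes on its tangent spaces.

\begin{theorem}\label{model}
For each $p$ there is $\a_p<1$ such that, for $n=p+1$ and $\a>\a_p$, an
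$\a$-regular short graph has no bumps.
\end{theorem}

The first estimate holds in any codimension. The second one requires no
regularity beyond continuity.

\begin{proposition}\label{upper}
Let $X$ be $\a$-regular, $1/2\leq\a\leq1$. Then there is $C$ such that any
bump of sufficiently small height $H$ has density at most $CH^{-n(1-\a)}$.
\end{proposition}

\begin{proposition}\label{growth}
If $p<n$ there is $\eta=\eta(n,p)\in(0,1/2)$ such that, for any bump
$(\Phi,S,H)$ of any short graph, there is a bump $(\Phi',S',H')$ of at least
twice the density with $S'\subset S$ and $\eta H\leq H'\leq H/2$.
\end{proposition}

\noindent\emph{Proof of Theorem \ref{model}:} Suppose there is a bump.
Iterating Proposition \ref{growth} gives bumps of heights $H_k\to0$, with
$H_k\geq\eta^kH_0$, and of densities at least a constant times $2^k$. If
$\a\geq1/2$, Proposition \ref{upper} then yields $2\leq\eta^{-n(1-\a)}$.
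Therefore we can take
$$
\a_p=\max\Big\{\frac12,\;1-\frac{\log2}{(p+1)\log(1/\eta(p+1,p))}\Big\}.
$$
\qed

\section{The upper bound for the density}

\noindent\emph{Proof of Proposition \ref{upper}:} Constants may depend on $X$.
Let $(\Phi,S,H)$ be a bump with $H\leq1$, and let $\mathcal B$ be the set of all
$b\in\R^n$ such that $|\<b,x-x_S\>|\leq H/2$ on $S$. This is an ellipsoid of
volume $c_nH^n/|S|$.

For $b\in\mathcal B$, the minimum of $\Phi(x)-\<b,x-x_S\>$ on $S$ lies in
$[-H/2,0]$ and is attained at some $x_b\in\frac12S$. Hence there is an affine
function $l_b$ with gradient $b$ and $\sup_S|l_b|\leq H$ such that
$\Phi_b=\Phi-l_b$ is nonnegative on $S$ and vanishes at $x_b$. By $(b)$ we have
$\disc\Phi_b\leq2$. We claim that
\be\label{touch}
\Phi_b(x_b+h)\leq C\big(|h|^{1+\a}+H^{-1}|h|^{1+2\a}\big)
\ee
whenever the ball of radius $|h|$ about $x_b$ is contained in $S$.

Write $x=x_b$, let $Z=Z_{\Phi_b}(X(x))$ and let $t$ be the first component of
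$Z$. From (\ref{L}) we have $L_\Phi(1)=s$ and
$L_\Phi(\<e,\,\cdot-x\>)=-\<e,t\>$. Thus $|s|+|t|\leq C/H$. Since $x$ is a
critical point of $\Phi_b\circ X$, the vector $Z$ is $Q$-orthogonal to the image
of $dX_x$. So the vertical vector $N=Z-dX_x(t)$ satisfies
$Q(N)=Q(Z)=-\disc\Phi_b$, and its $v$-component has length at most $\sqrt2$.

The vector $\delta=X(x+h)+X(x-h)-2X(x)$ is vertical and of size
$O(|h|^{1+\a})$, and
$$
\Phi_b(x+h)+\Phi_b(x-h)=s\big(D(x,x+h)+D(x,x-h)\big)
+2Q(N,\delta)+2Q(dX_x(t),\delta).
$$
The first two terms on the right-hand side are bounded as in (\ref{touch}).
For the last one, let $e$ be a unit vector and $y=x+|h|e$. By polarization,
$$
2Q\big(X(y)-X(x),X(x\pm h)-X(x)\big)=D(y,x)+D(x\pm h,x)-D(y,x\pm h),
$$
so that $Q(X(y)-X(x),\delta)=O(|h|^{2+2\a})$. Now $X(y)-X(x)$ differs from
$|h|dX_x(e)$ by a vertical vector of size $O(|h|^{1+\a})$. Hence
$Q(dX_x(e),\delta)=O(|h|^{1+2\a})$. Since $\Phi_b(x-h)\geq0$, the claim follows.

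Apply (\ref{touch}) with $b=0$, $x_b=x_S$ and $h$ a shortest semiaxis of $S$.
The left-hand side is at least $H$, and $\a\geq1/2$ gives $|h|\geq H/C$.
Set $r=H^2$. For small $H$ the ball of radius $2r$ about any $x_b$ then lies in
$S$, and on this ball $\Phi_b\leq Cr^{1+\a}$.

Suppose that $|x_b-x_{b'}|\leq r$. The affine function
$l_{b'}-l_b=\Phi_b-\Phi_{b'}$ is nonnegative at $x_{b'}$ and at most
$Cr^{1+\a}$ on the ball of radius $r$ about $x_{b'}$. Thus
$|b-b'|\leq Cr^\a$. Covering $\frac12S$ by $C|S|r^{-n}$ sets of diameter $r$,
we obtain
$$
c_nH^n/|S|=|\mathcal B|\leq C|S|\,r^{-n(1-\a)},
$$
which is the desired estimate.\qed

\section{The growth of the density}

We prove Proposition \ref{growth} by contradiction. A sequence of
counterexamples will be blown up to a sequence of the kind defined next, and
we show that such sequences exist only if $p\geq n$. The difficulty is that a
bump gives no a priori bound on the graph itself.

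Let $B_R$ be the closed ball of radius $R$ about the origin. Consider short
graphs $X_j$, whose domains $\Omega_j$ contain any given ball for large $j$,
together with test functions $\Psi_j$. Set
$$
\Psi_j^*(\beta)=\max_{x\in\Omega_j}\big(\<\beta,x\>-\Psi_j(x)\big).
$$
We call $(X_j,\Psi_j)$ an \emph{$M$-sequence} if the following conditions hold.
\begin{itemize}
\item[(i)] $\Psi_j\geq0$ on $\Omega_j$, $\Psi_j(0)=0$, and
$\Psi_j^*(\beta)\to\frac12\<P\beta,\beta\>$ locally uniformly, where $P$ is an
orthogonal projection.
\item[(ii)] $\limsup\disc\Psi_j\leq2$ and $L_{\Psi_j}\to0$.
\item[(iii)] Given $H,R>0$, for all large $j$ every bump of $X_j$ of height $H$
with $S\subset B_R$ has density at most $M$.
\end{itemize}
Since $\Psi_j(x)\geq\<\beta,x\>-\Psi_j^*(\beta)$ for all $\beta$, condition
$(i)$ gives
\be\label{below}
\Psi_j(x)\geq|x|^2/2-o(1)
\ee
uniformly on compact sets.

The first lemma says that no test function of moderate size has a thin
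sublevel set.

\begin{lemma}\label{thin}
There is $\tau=\tau(n,M)\in(0,1/6)$ such that, for any $M$-sequence and all
large $j$, no test function $\Theta$ satisfies the following conditions on
$X_j$:
\begin{itemize}
\item[(1)] $\disc\Theta\leq10$, and $|L_\Theta(l)|\leq2\tau\sup_{B_2}|l|$ for
every affine $l$;
\item[(2)] the minimum $m$ of $\Theta$ on $B_{20}$ lies in $[-1/10,1/20]$;
\item[(3)] the set $\{y\in B_{20}:\Theta(y)\leq1/4\}$ is contained in
$\{y\in B_2:|\<e,y\>|\leq3\tau\}$ for some unit vector $e$.
\end{itemize}
\end{lemma}

\proof Given such a $\Theta$, let $S$ be the ellipsoid centered at a minimum
point, with semiaxis $24\tau$ in the direction $e$ and $16$ in the orthogonal
directions. Then $S\subset B_{20}$, and $\frac12S$ contains the sublevel set in
$(3)$. Hence $\Theta-m\geq1/5$ on $S\setminus\frac12S$.

The ellipsoid $S$ enlarged by the factor $1/(6\tau)$ contains $B_2$, so
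$\sup_{B_2}|l|\leq\sup_S|l|/(6\tau)$ and $|L_\Theta(l)|\leq\sup_S|l|$. Moreover,
$\disc(\Theta-m)\leq11$. Therefore $((\Theta-m)/4,S,1/20)$ is a bump. Its
density is $c/\tau$ with $c=c(n)>0$, and this contradicts $(iii)$ once
$\tau<c/M$.\qed

The next lemma provides the compactness.

\begin{lemma}\label{bound}
For any $M$-sequence we have $P=I$. Moreover, for large $j$ there is a
vertical motion after which $X_j(0)=0$ and $|X_j|\leq C$ on $B_{\tau/2}$.
In particular, $D_j\leq C$ on $B_{\tau/2}\times B_{\tau/2}$. The constants
depend only on $n$ and $M$.
\end{lemma}

\proof Suppose that $Pe=0$ for a unit vector $e$. Taking $\beta=\pm e/\tau$
gives $\Psi_j(y)\geq|\<e,y\>|/\tau-o(1)$. By (\ref{below}), the function
$\Theta=\Psi_j$ then contradicts Lemma \ref{thin}. Thus $P=I$.

We fix a large $j$ and drop it from the notation.
\medskip

\noindent\emph{Step 1: A simplex on whose vertices $D$ is bounded.}
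Set $\tau_0=\tau$ and $\tau_k=\tau/(20n)$ for $1\leq k\leq n$. Starting with
$y_0=0$, define inductively
$$
\Theta_k=\Psi+\sum_{i=0}^k\tau_iD_{y_i},\qquad
K_k=\{y\in B_{20}:\Theta_k(y)\leq1\},
$$
where $y_k$, $k\geq1$, is a point of $K_{k-1}$ whose distance $d_k$ from the
span of $y_0,\ldots,y_{k-1}$ is largest.

All the summands are nonnegative on the graph. Hence
\be\label{pairs}
D(y_i,y_k)\leq1/\tau_i\quad\mbox{for}\;\;i<k.
\ee
The case $i=0$ gives $\Theta_k(0)\leq1/20$. So $K_k$ contains the origin, and
the construction can be carried out. By (\ref{below}) we have $K_k\subset B_2$.
Clearly $d_1\geq\cdots\geq d_n$.

Let $\Theta=\Theta_n$. From (\ref{add}) and $(ii)$ we obtain
\be\label{size}
\disc\Theta\leq4,\qquad|L_\Theta(l)|\leq2\tau\sup_{B_2}|l|.
\ee
The set $K_n\subset K_{n-1}$ is within distance $d_n$ of a hyperplane through
the origin. Hence $d_n>\tau$ by Lemma \ref{thin}. Thus $y_1,\ldots,y_n$ is a
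basis of $\R^n$ contained in $B_2$ whose determinant is at least $\tau^n$ in
absolute value.
\medskip

\noindent\emph{Step 2: The convex envelope of $\Theta|_{B_{20}}$ is at most $1$
on $B_\tau$.} Otherwise there is an affine function $l\leq\Theta$ on $B_{20}$
that exceeds $1$ at a point of $B_\tau$. Since $l(0)\leq1/20$, we have
$|\nabla l|\geq1/(2\tau)$. Setting $e=\nabla l/|\nabla l|$, it follows that
$$
\Theta(y)\geq l(y)\geq\<e,y\>/(2\tau)\quad\mbox{if}\;\;\<e,y\>\geq\tau.
$$
Consider $\Theta'(y)=\Theta(y)-\<e,y\>/(10\tau)$ on $B_{20}$. We have
$\Theta'>1/4$ if $\<e,y\>\geq\tau$ or $\<e,y\>\leq-3\tau$, and
$\Theta'\geq\Theta-1/10$ at the remaining points. Also $\Theta'(0)\leq1/20$.
By (\ref{size}) we have $\disc\Theta'\leq5$, while $L_{\Theta'}=L_\Theta$.
Hence $\Theta'$ contradicts Lemma \ref{thin}.
\medskip

\noindent\emph{Step 3: The bound.} After a vertical motion we have $X(0)=0$ and
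$v(y_k)=0$ for all $k$. Let $E$ be the linear map with $Ey_k=f(y_k)$. Then
$D(y_i,y_k)=\<y_i-y_k,E(y_i-y_k)\>$, so the symmetric part of $E$ is bounded by
(\ref{pairs}). A further vertical motion removes its skew-symmetric part, and
then $|f(y_k)|\leq C$.

For $y\in B_{20}$ we have $0\leq D(y,y_k)\leq\Theta(y)/\tau_k$ and
$$
D(y,0)-D(y,y_k)=\<y_k,f(y)\>+\<y-y_k,f(y_k)\>.
$$
Hence $|f(y)|\leq C(1+\Theta(y))$.

Let $x\in B_{\tau/2}$ and let $e$ be a unit vector. By Step 2, the point
$x+\tau e/2$ is a convex combination $\sum q_ix_i$ of points of $B_{20}$ with
$\sum q_i\Theta(x_i)\leq1$. Since $f$ is monotone,
$$
\frac\tau2\<e,f(x)\>=\sum q_i\<x_i-x,f(x)\>\leq\sum q_i\<x_i-x,f(x_i)\>\leq C.
$$
Thus $f$ is bounded on $B_{\tau/2}$. So is $v$, because
$|v(x)|^2\leq\<x,f(x)\>$.\qed

\begin{lemma}\label{limit}
If there is an $M$-sequence, then $p\geq n$.
\end{lemma}

\proof Given $\xi\in\R^n$, let $\xi_j$ be a point where the maximum defining
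$\Psi_j^*(\xi)$ is attained. It is a subgradient at $\xi$ of the convex function
$\Psi_j^*$. Since $\Psi_j^*\to|\cdot|^2/2$, we obtain
\be\label{contact}
\xi_j\to\xi,\qquad\Psi_j(\xi_j)\to|\xi|^2/2.
\ee
For fixed $r>0$, apply the blow-up at $\xi_j$ of scale $r$ to $X_j$ and to
$\Psi_j-\<\xi,\,\cdot\,\>+\Psi_j^*(\xi)$. The result is again an $M$-sequence,
with the same $M$. Indeed, $(ii)$ and $(iii)$ are preserved, and the new
conjugate function is
$$
r^{-2}\big(\Psi_j^*(\xi+r\beta)-\Psi_j^*(\xi)-r\<\beta,\xi_j\>\big)\to|\beta|^2/2.
$$
By Lemma \ref{bound}, for large $j$ we have $D_j\leq Cr^4$ on pairs of points
within distance $\tau r/2$ of $\xi_j$. The choice $\xi=x$ and $r=4|x-y|/\tau$
gives
\be\label{four}
\limsup_{j\to\infty}D_j(x,y)\leq C|x-y|^4\quad\mbox{for all}\;\;x,y\in\R^n.
\ee

Normalize $X_j$ as in Lemma \ref{bound} and work in the interior of
$B_{\tau/2}$. By (\ref{short}) we have $|v_j(x)-v_j(y)|^2\leq C|x-y|$. Along a
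subsequence, $v_j\to v$ uniformly and $f_j\to f$ weakly$^*$ in $L^\infty$.
By (\ref{second}) and (\ref{four}) the second differences of $v$ are
$O(|h|^2)$, so $v$ is of class $C^{1,1}$. The functions $D_j$ are uniformly
bounded. Hence (\ref{four}) and Fatou's lemma give, for each $h$ and almost
every $x$, that
$$
0\leq\<h,f(x+h)-f(x)\>-|v(x+h)-v(x)|^2\leq C|h|^4.
$$
Divide by $|h|^2$ and let $h\to0$ along a fixed direction. We obtain
$\partial_e\<e,f\>=|\partial_ev|^2$ as distributions, for every $e\in\R^n$.
Polarizing and eliminating $f$ yields
$$
\partial_{e'}^2|\partial_ev|^2+\partial_e^2|\partial_{e'}v|^2
-2\partial_e\partial_{e'}\<\partial_ev,\partial_{e'}v\>=0.
$$
If $A$ is the $\R^p$-valued Hessian of $v$, the left-hand side equals
$2|A(e,e')|^2-2\<A(e,e),A(e',e')\>$. This is an identity for smooth maps, and it
extends to $W^{2,2}$ by approximation. Thus at almost every point the Gauss
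equation
\be\label{gauss}
\<A(e,e),A(e',e')\>=|A(e,e')|^2
\ee
holds for all $e,e'\in\R^n$.

We now pass to the limit in the test functions. Since $X_j(0)=0$ and
$\Psi_j(0)=0$, we can write
$$
\Psi_j=s_jQ+\<a_j,f\>+\<b_j,x\>+2\<\nu_j,v\>,\qquad
\disc\Psi_j=|\nu_j|^2-\<a_j,b_j\>.
$$
By $(ii)$ and (\ref{L}), both $s_j$ and $a_j$ tend to zero. From $\Psi_j\geq0$
on $B_{\tau/2}$ we get $|b_j|\leq C(1+|\nu_j|)$. The bound on the discriminant
then shows that $\nu_j$ and $b_j$ are bounded. Along a subsequence, $\Psi_j(x)$
converges uniformly to $\<b,x\>+2\<\nu,v(x)\>$. This limit is $|x|^2/2$ by
(\ref{contact}). Therefore $2\<\nu,A(e,e)\>=|e|^2$ almost everywhere.

We conclude with Otsuki's argument, at a point where both relations hold.
Let $e$ minimize $|A(e,e)|$ on the unit sphere. The minimum is positive, and
$\<A(e,e),A(e,e')\>=|A(e,e)|^2\<e,e'\>$ for all $e'$. If $p<n$, there is a unit
vector $e'$ with $A(e,e')=0$, and it must be orthogonal to $e$. For
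$e_t=\cos t\,e+\sin t\,e'$ we have
$A(e_t,e_t)=\cos^2t\,A(e,e)+\sin^2t\,A(e',e')$. Minimality gives
$\<A(e,e),A(e',e')\>\geq|A(e,e)|^2>0$, contrary to (\ref{gauss}).\qed

\noindent\emph{Proof of Proposition \ref{growth}:} Suppose that the statement
fails for $\eta=1/j$, for every $j\geq3$. After dilations, we have short graphs
$X_j$ over $B_1$ with bumps $(\Phi_j,B_1,1)$, such that every bump of $X_j$ with
height in $[1/j,1/2]$ has density less than $2/|B_1|$.

The functions $G_j(b)=\max_{x\in B_1}(\<b,x\>-\Phi_j(x))$ are convex,
$1$-Lipschitz and vanish at the origin. A subsequence converges locally
uniformly to a convex function $G$. By Alexandrov's theorem, a convex function
has a second order Taylor expansion almost everywhere. Choose $b_0$ with
$|b_0|<1/2$ such that
$$
G(b_0+\beta)=G(b_0)+\<x_0,\beta\>+\tfrac12\<P\beta,\beta\>+o(|\beta|^2),
\qquad P\geq0.
$$
Let $x_j$ attain the maximum defining $G_j(b_0)$. Then $x_j\in B_{1/2}$ by
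$(a)$. Moreover $x_j\to x_0$, since $x_j$ is a subgradient of $G_j$ at $b_0$.
Take $r_j\to0$ so slowly that
$$
r_j^{-2}\big(|x_j-x_0|+\sup\nolimits_{B_1}|G_j-G|+1/j\big)\to0.
$$

Apply the blow-up at $x_j$ of scale $r_j$ to $X_j$ and to
$\Phi_j-\<b_0,\,\cdot\,\>+G_j(b_0)$, and call $\Psi_j$ the resulting test
function. The new domains exhaust $\R^n$, we have $\Psi_j\geq0=\Psi_j(0)$, and
$$
\Psi_j^*(\beta)=r_j^{-2}\big(G_j(b_0+r_j\beta)-G_j(b_0)-r_j\<\beta,x_j\>\big)
\to\tfrac12\<P\beta,\beta\>
$$
locally uniformly. Condition $(b)$ for $\Phi_j$ gives $\disc\Psi_j\leq2$ and
$$
|L_{\Psi_j}(\<b,\,\cdot\,\>+c)|\leq2r_j|b|+r_j^2|c|.
$$
A bump of fixed height $H$ of the new graph comes from a bump of $X_j$ with the
same density and with height $r_j^2H$, which lies in $[1/j,1/2]$ for large $j$.

Finally, a fixed linear change of $x$ turns $P$ into an orthogonal projection
and multiplies all densities by a constant. We obtain an $M$-sequence for some
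$M$, and this contradicts Lemma \ref{limit}.\qed

\section{The proof of Theorem \ref{main}}

We use the following elementary fact.

\begin{lemma}\label{affine}
Let $u$ be a $1$-Lipschitz map from a convex subset of $\R^n$ into a Euclidean
space. If $u$ preserves the distances between the points $y_1,\ldots,y_m$, then
it is affine on their convex hull.
\end{lemma}

\proof Consider a convex combination $y=\sum q_iy_i$, and set
$\bar u=\sum q_iu(y_i)$. By assumption,
$\sum q_i|u(y_i)-\bar u|^2=\sum q_i|y_i-y|^2$. Hence
$$
|u(y)-\bar u|^2=\sum q_i|u(y)-u(y_i)|^2-\sum q_i|y-y_i|^2\leq0.
$$
\qed

\noindent\emph{Proof of Theorem \ref{main}:} Let $\a_p$ be given by Theorem
\ref{model}, and consider first the case $c=0$. We may assume that the given
point is the origin, that $u(0)=0$ and that $du_0$ is the inclusion of $\R^n$
in $\R^n\times\R^p$. Write $u=(u',v)$ and set
$$
x=\tfrac12(y+u'(y)),\qquad f=2(y-u'(y)).
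$$
On a small ball about the origin, $y\mapsto x$ is a $C^{1,\a}$ diffeomorphism.
Regard $X=(x,f,v)$ as a function of $x\in B_r$. If $x,\tilde x$ correspond to
$y,\tilde y$ and $\gamma(t)=u(y+t(\tilde y-y))$, then
$$
D(x,\tilde x)=|\tilde y-y|^2-|u(\tilde y)-u(y)|^2
=\int_0^1|\gamma'(t)-(\gamma(1)-\gamma(0))|^2dt.
$$
Thus $X$ is an $\a$-regular short graph.

Let $W\subset\R^n$ be a subspace of dimension $p+1$. Restrict $X$ to
$B_r\cap W$ and replace $f$ by its orthogonal projection onto $W$. This does not
change $D$, so we obtain an $\a$-regular short graph in dimension $p+1$.
By Theorem \ref{model} it has no bumps.

Let $K=\{x\in W:r/10\leq|x|\leq r\}$. We claim that $\Phi(0)\geq\min_K\Phi$ for
every test function of this graph. If not, $\Phi$ attains its minimum $m$ on
$B_r\cap W$ at a point of norm less than $r/10$. Then $\Phi-m$ satisfies $(a)$
on the ball of radius $4r/5$ about that point, and a small multiple of it gives
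a bump. This proves the claim.

The test functions form a finite-dimensional vector space. By the separation
theorem for convex sets, there are points $x_i\in K$ and weights $q_i>0$ of sum
one such that
$$
\Phi(0)=\sum q_i\Phi(x_i)\quad\mbox{for all test functions}\;\;\Phi.
$$
Linear functions give $\sum q_ix_i=0$. The function $D_0$ gives $D(0,x_i)=0$,
and then $D_{x_k}$ gives $D(x_k,x_i)=0$. By Lemma \ref{affine}, the map $u$ is
affine on the convex hull of the origin and the corresponding points $y_i$.
There it coincides with $du_0$, so that $y_i=x_i$. Since $\sum q_iy_i=0$, the
origin is an interior point of a segment in $W$ on which $u=du_0$.

Let $\Delta$ be the set of vectors $e$ such that $u(te)=du_0(te)$ for small
$|t|$. By Lemma \ref{affine}, it is a subspace and $u=du_0$ on a neighborhood of
the origin in $\Delta$. We have shown that $\Delta$ meets every subspace of
dimension $p+1$ nontrivially. Hence $\dim\Delta\geq n-p$.

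If $c\neq0$ we may assume that $c=\pm1$, and we use Pogorelov's transformation.
Realize $\Q_c^n$ in the quadric $cy_0^2+|y'|^2=c$ of $\R\times\R^n$, and
likewise $\Q_c^{n+p}$. Write $u=(u_0,u')$, and let the given point and its image
both be $(1,0)$. With $\ell=y_0+u_0$, the quadratic form
$$
c\,\ell\,(y_0-u_0)+|y'|^2-|u'|^2
$$
vanishes on the map $Y=(y,u(y))$ and on its differential. The same is then true
for $Y/\ell$, along which $\ell$ is constant. Thus $\bar y=y'/\ell$ and
$\bar u=u'/\ell$ satisfy $|d\bar y|=|d\bar u|$. Near the given point $\bar y$ is
a chart, and $\bar y\mapsto\bar u$ is a $C^{1,\a}$ isometric immersion between
Euclidean spaces. By the first case, $\bar u=T\bar y$ near the origin of a
subspace $\Delta$ of dimension $n-p$, where $T$ is a linear isometry. For small
$y'\in\Delta$ this gives $u'=Ty'$, and hence $u_0=y_0$.\qed

\noindent\emph{Proof of Corollary \ref{cor}:} Let $u$ take values in $\R^{n+p}$
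and be defined near $B_R\subset\R^n$. The map
$$
\hat u(y)=(y,u(y),|y|^2-|u(y)|^2)
$$
is affine on any segment on which $u$ is affine. By Theorem \ref{main}, no
interior point of $B_R$ is sent to an extreme point of the convex hull of
$\hat u(B_R)$. Hence $\hat u(0)$ is a convex combination $\sum q_i\hat u(y_i)$,
with $q_i>0$, for at most $m=2n+p+2$ points $y_i\in\partial B_R$. It follows that
$$
\sum_{i,k}q_iq_k\big(|y_i-y_k|^2-|u(y_i)-u(y_k)|^2\big)=0.
$$
All terms are nonnegative, so $u$ is affine on the convex hull of the $y_i$ by
Lemma \ref{affine}. We may assume that $q_1\geq1/m$. Then the hull contains the
segment from $-y_1/m$ to $y_1$.

In particular $\max_{\partial B_R}|u-u(0)|=R$. This equality passes to uniform
limits and fails for strictly short maps, which proves $(i)$.

For $(ii)$ let $R\to\infty$. We find unit vectors $e$ and $E$ with
$u(te)=u(0)+tE$ for all $t\in\R$. Letting $t\to\pm\infty$ in
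$|u(y)-u(te)|\leq|y-te|$ gives $\<u(y)-u(0),E\>=\<y,e\>$. Hence
$\partial_eu=E$ everywhere, and $u$ splits off a line. The other factor has the
same codimension, so the argument can be repeated $n-p$ times. For a closed flat
manifold we pass to the universal cover and note that a cylinder is unbounded.

For $(iii)$ set $Y(y)=(y,u(y))$. Suppose that the origin is not in the convex
hull of $Y(\Sf^n)$, so that some linear function $\ell$ is positive on this set.
By Theorem \ref{main}, through each point of $\Sf^n$ passes a geodesic arc along
which $Y$ stays in a linear plane. Then each point in the compact image of
$Y/\ell(Y)$ is interior to a segment of that image, which is impossible.
Hence $\sum q_iY(y_i)=0$ for some $q_i>0$. As $u$ does not increase distances,
$\<u(y),u(y_i)\>\geq\<y,y_i\>$ for all $y$. The weighted sums of both sides
vanish, so equality holds, and $u(-y_1)=-u(y_1)$. Therefore every meridian from
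$y_1$ to $-y_1$ is mapped to a minimizing geodesic. That is,
$u(\cos t\,y_1+\sin t\,e)=\cos t\,u(y_1)+\sin t\,du_{y_1}(e)$ for all unit
vectors $e\perp y_1$.

For $(iv)$, recall that $\Q^{2n-2}_{\tilde c}$ is an umbilical hypersurface of
$\Q_c^{2n-1}$ that contains no geodesic segment of the ambient space. Now apply
Theorem \ref{main} with $p=n-1$.\qed

\section{The case of type number three}

In this section we prove Theorem \ref{allen}. We combine the exterior algebra of
the classical proof with the commutator estimate of \cite{cds}. In a chart, let
$u_\epsilon$ be the standard mollification of a $C^{1,\a}$ isometric immersion
$u$ of a smooth metric $g$, and let $g_\epsilon$ be the metric it induces. That
estimate gives, on compact subsets,
\be\label{comm}
\|u_\epsilon\|_{C^2}=O(\epsilon^{\a-1}),\qquad
\|g_\epsilon-g\|_{C^k}=O(\epsilon^{2\a-k}),\quad k=0,1,2.
\ee

For smooth vector fields $Y,Z$ consider the curvature two-form
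$\omega^{YZ}=g(R(\cdot,\cdot)Z,Y)$ and the distributional $\R^{n+p}$-valued
one-form $\psi^Y=\nabla du(Y,\cdot)$.

\begin{lemma}\label{wedge}
If $u$ has codimension $p$ and $\a>(2p+1)/(2p+2)$, then
$\psi^Y\wedge(\omega^{YZ})^p=0$.
\end{lemma}

\proof Write $\omega=\omega^{YZ}$, and let $\omega_\epsilon$ be the
corresponding form of $g_\epsilon$. If $\mathrm{II}_\epsilon$ is the second
fundamental form of $u_\epsilon$, the Gauss equation reads
$\omega_\epsilon=\<\mathrm{II}_\epsilon(Y,\cdot)\wedge
\mathrm{II}_\epsilon(Z,\cdot)\>$. Since $\mathrm{II}_\epsilon(Y,\cdot)$ has
only $p$ components in a normal frame, we have
\be\label{zero}
\mathrm{II}_\epsilon(Y,\cdot)\wedge\omega_\epsilon^p=0.
\ee

Let $\Gamma$ be the difference of the Levi-Civita connections of $g_\epsilon$
and $g$. The curvature tensors differ by $d^\nabla\Gamma+\Gamma\wedge\Gamma$.
Setting $\theta=g_\epsilon(\Gamma(\cdot,Z),Y)$, we obtain from (\ref{comm}) that
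$$
\omega_\epsilon=\omega+d\theta+\rho,
$$
where $\theta$ and $\rho$ are $O(\epsilon^{2\a-1})$ and their first derivatives
are $O(\epsilon^{2\a-2})$. The form
$\psi_\epsilon=\nabla du_\epsilon(Y,\cdot)=d(Yu_\epsilon)-du_\epsilon(\nabla Y)$
and its exterior derivative are $O(\epsilon^{\a-1})$. It differs from
$\mathrm{II}_\epsilon(Y,\cdot)$ by $O(\epsilon^{2\a-1})$. So (\ref{zero}) gives
$$
\psi_\epsilon\wedge\omega_\epsilon^p=O(\epsilon^{(2p+2)\a-2p-1})\to0.
$$

Next, $\omega_\epsilon^p-\omega^p=(d\theta+\rho)\wedge\Sigma$ with
$\Sigma=\sum_{k=0}^{p-1}\omega_\epsilon^k\wedge\omega^{p-1-k}$. Since
$d\omega_\epsilon=d\omega+d\rho$, both $\Sigma$ and $d\Sigma$ are
$O(\epsilon^{(p-1)(2\a-2)})$. Pair
$\psi_\epsilon\wedge(\omega_\epsilon^p-\omega^p)$ with a compactly supported
smooth form and integrate $d\theta$ by parts. The result is
$O(\epsilon^{(2p+1)\a-2p})$, which also tends to zero. The lemma follows, since
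$\psi_\epsilon\to\psi^Y$ as distributions.\qed

\noindent\emph{Proof of Theorem \ref{allen}:} By Allendoerfer's theorem
\cite{al}, any smooth isometric immersion of $M^n$ into $\R^{n+p}$ is congruent
to $F$. Hence it suffices to show that $u$ is smooth, and we can argue locally.

Let $\mathrm{II}$ be the second fundamental form of $F$, let $A_a$ be the shape
operators of an orthonormal normal frame, and set $b_a^Y=g(A_aY,\cdot)$. Call a
triple of tangent vectors \emph{generic} if the $3p$ associated one-forms are
independent. By assumption, the generic triples at a point form a nonempty
Zariski open set. So there is a local frame $Y_1,\ldots,Y_n$ in which any three
distinct vectors form a generic triple.

Let $(Y,Z,Z')$ be a generic triple of vector fields. By the Gauss equation of
$F$ we have $\omega^{YZ}=\sum_ab_a^Y\wedge b_a^Z$. Its $p$-th power is a nonzero
multiple of the product of the $2p$ forms $b_a^Y,b_a^Z$. By Lemma \ref{wedge},
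$\psi^Y$ is a combination of these forms with distributional coefficients. The
same holds with $Z'$ in place of $Z$, and therefore
$\psi^Y=\sum_a\mu_a^Yb_a^Y$. This applies to $Y_i$, $Y_k$ and $Y_i+Y_k$, and
linearity gives $\mu_a^{Y_i}=\mu_a^{Y_k}$.

Thus for each component $h$ of $u$ there is a distributional normal field $\mu$
along $F$ such that
\be\label{hess}
\nabla_Y\grad h=A_\mu Y.
\ee
Differentiating (\ref{hess}) and using the Codazzi equation of $F$, we obtain
$$
R(Y,Z)\grad h=A_{\nabla_Y^\perp\mu}Z-A_{\nabla_Z^\perp\mu}Y.
$$
By the Gauss equation, this says that
$\zeta(Y)=\nabla_Y^\perp\mu+\mathrm{II}(Y,\grad h)$ satisfies
$A_{\zeta(Y)}Z=A_{\zeta(Z)}Y$. The vectors $A_aY_i$ and $A_aY_k$ are
independent for $i\neq k$, so $\zeta=0$. Together with (\ref{hess}), this means
that $F_*\grad h+\mu$ has zero differential. It is then a constant vector
$\xi\in\R^{n+p}$, and $h-\<F,\xi\>$ is constant. Hence $u$ is smooth.\qed

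\end{document}
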